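\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath,enumerate}
\usepackage{hyperref}
\usepackage[top=30truemm,bottom=30truemm,left=25truemm,right=25truemm]{geometry}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bY}{\overline{Y}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Duality for reductive pairs $(G,H)$ over a $p$-adic field}
\author{Claude}
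\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H\subset G$ be connected reductive groups over a $p$-adic field, and let $\pi$ be an admissible representation of $G$. We prove that the restrictions of $\pi$ and $\pi^\vee$ to $H$ satisfy a Poincar\'e--Lefschetz duality whose boundary terms are Jacquet modules of $\pi$. The pair need not be symmetric or spherical, and no involution taking $\pi$ to $\pi^\vee$ is used. We obtain a long exact sequence linking the branching problems for $\pi$ and $\pi^\vee$ in all degrees, and an explicit pairing between their $H$-invariant linear forms, whose kernels we determine. We also show that the cohomological dual of $C_c^\infty(H\backslash G)$ is a complex of Radon transforms. For $H=G$ the theorem is the identification of cohomological duality with Aubert--Zelevinsky duality.
\end{abstract}
\maketitle
\tableofcontents

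\section{Introduction}
Let $F$ be a finite extension of $\mathbb{Q}_p$. Let $G$ be a connected reductive group over $F$ and let $H$ be a connected reductive subgroup. We identify groups with their $F$-points, and all representations are smooth and complex. For an admissible representation $\pi$ of $G$, put
\[m(\pi)=\dim\Hom_H(\pi,\CC).\]
The Gelfand--Kazhdan method bounds only the product $m(\pi)m(\pi^\vee)$; see \cite{AGS}. To separate the two factors, one usually needs an automorphism of $G$ which preserves $H$ and takes $\pi$ to $\pi^\vee$. Lu \cite{Lu} proved twisted multiplicity one for $(\GL_n(D),\GL_n(E))$ in this way, with $D$ a quaternion algebra. He pointed out that the other inner forms of $\GL_{2n}$ lack such an automorphism, and the same obstacle appears in the recent work of Li--Lu--Xiao \cite{LLX}. This raises a general question: how are $\pi|_H$ and $\pi^\vee|_H$ related? We answer it by a duality theorem which holds for every pair $(G,H)$.

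Let $S$ be a maximal split torus of $H$ and let $\mathfrak a^+\subset X_*(S)\otimes\mathbb R$ be a closed Weyl chamber of $H$. Choose a rational simplicial fan $\Sigma$ with support $\mathfrak a^+$, such that each weight of $S$ in $\mathrm{Lie}(G)$ has constant sign ($+$, $-$ or $0$) on the relative interior of each cone. A cone $\sigma\in\Sigma$ determines a parabolic subgroup $P_\sigma=M_\sigma N_\sigma$ of $G$. The weights in $M_\sigma$ vanish on the interior of $\sigma$, and those in $N_\sigma$ are positive there. Put
\[Q_\sigma=P_\sigma\cap H,\qquad H_\sigma=M_\sigma\cap H,\]
and let $\delta_{P_\sigma},\delta_{Q_\sigma}$ be the modulus characters. For a representation $V$ of $G$, let $V_\sigma$ be the space of $N_\sigma$-coinvariants. If $\sigma$ is a face of $\tau$, then $Q_\tau\subset Q_\sigma$ and $V_\tau$ is a quotient of $V_\sigma$. With the usual incidence signs we get a complex of representations of $H$,
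\begin{equation}\label{eq:C}
C^\bullet(V):\quad V\longrightarrow\bigoplus_{\dim\sigma=1}\Ind_{Q_\sigma}^HV_\sigma\longrightarrow\bigoplus_{\dim\sigma=2}\Ind_{Q_\sigma}^HV_\sigma\longrightarrow\cdots,
\end{equation}
with $V$ in degree $0$. Induction is unnormalized. Note that the Jacquet modules are taken in $G$, while the induction is taken in $H$.

For a bounded complex $C$ of representations of $H$, let $\HH^i(C)$ be the $i$-th cohomology of its derived $H$-coinvariants. Thus $\HH^{-i}(V)=H_i(H,V)$, whose linear dual is $\Ext^i_H(V,\CC)$. Define the \emph{boundary homology} of $\pi$ by $B^i(\pi)=\HH^{i+1}(C^{\geq1}(\pi))$. By Shapiro's lemma there is a spectral sequence
\begin{equation}\label{eq:ss}
E_1^{a,-b}=\bigoplus_{\dim\sigma=a+1}H_b(H_\sigma,\pi_\sigma\otimes\delta_{Q_\sigma}^{-1})\Longrightarrow B^{a-b}(\pi)\qquad(a,b\geq0).
\end{equation}
So $B^\bullet(\pi)$ is built from the branching problems of the Levi pairs $(M_\sigma,H_\sigma)$.

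The complex \eqref{eq:C} gives a map $H_0(H,\pi)\to B^0(\pi)$. An element of $\Hom_H(\pi,\CC)$ which factors through this map will be called a \emph{boundary period}. The basic examples are the closed orbit integrals
\begin{equation}\label{eq:closed}
v\mapsto\int_{Q_\sigma\backslash H}\ell_\sigma(\pi(h)v)\,dh,\qquad \ell_\sigma\in\Hom_{H_\sigma}(\pi_\sigma,\delta_{Q_\sigma}),\quad\dim\sigma=1.
\end{equation}
Let $m^\partial(\pi)$ be the dimension of the space of boundary periods. Our main result is as follows.

\begin{thm}\label{thm:main}
Let $\pi$ be an admissible representation of $G$ such that the spaces $\Ext^i_H(\pi^\vee,\CC)$ are finite dimensional.
\begin{enumerate}[(i)]
\item There is an exact sequence
\[0\to H_1(H,\pi)\to B^{-1}(\pi)\to\Hom_H(\pi^\vee,\CC)\to H_0(H,\pi)\to B^0(\pi)\to\Ext^1_H(\pi^\vee,\CC)\to0,\]
and for $i\geq2$ there are isomorphisms
\[H_i(H,\pi)\cong B^{-i}(\pi),\qquad \Ext^i_H(\pi^\vee,\CC)\cong B^{i-1}(\pi).\]
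\item Suppose also that $m(\pi)$ is finite. The middle arrow in (i) defines a pairing
\[\Hom_H(\pi,\CC)\times\Hom_H(\pi^\vee,\CC)\to\CC,\]
which is given by the finite sum \eqref{eq:pairing}. Its two kernels are exactly the boundary periods of $\pi$ and of $\pi^\vee$. In particular
\[m(\pi)-m^\partial(\pi)=m(\pi^\vee)-m^\partial(\pi^\vee).\]
\end{enumerate}
\end{thm}

The finiteness assumptions hold, for example, when $(G,H)$ is symmetric and $\pi$ has finite length \cite{AS}. They only simplify the statement. In general, (i) holds with $\Ext^i_H(\pi^\vee,\CC)$ replaced by a dense subspace (Proposition \ref{prop:les}). Twists are included: to study $\Ext_H^i(\pi,\pi')$ for an admissible representation $\pi'$ of $H$, apply the theorem to $\pi\boxtimes\pi'^\vee$ and the pair $(G\times H,H)$.

Theorem \ref{thm:main} comes from a statement about the whole restriction $\pi|_H$. For a finitely generated representation $W$ of $H$, let
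\[\DD_H(W)=R\Hom_H(W,C_c^\infty(H))\]
be its cohomological dual. In general $\pi|_H$ is neither admissible nor finitely generated. In \S2 we filter it by finitely generated subrepresentations $\pi_0\subset\pi_1\subset\cdots$ with union $\pi$, and we filter $\pi^\vee$ in the same way. For an $H$-stable subspace $W\subset V$, let $W_\sigma$ be the image of $W$ in $V_\sigma$, and let $C^\bullet(W)\subset C^\bullet(V)$ be the subcomplex formed with these images.

\begin{thm}\label{thm:dual}
Let $\pi$ be any admissible representation of $G$. For every $k\geq0$ there is an isomorphism
\[C^\bullet(\pi_k)\cong\DD_H\big((\pi^\vee)_k\big)\]
in the derived category of representations of $H$.
\end{thm}

The same proof gives the dual of the homogeneous space. Put
\[R^j=\bigoplus_{\dim\sigma=j}\ind_{H_\sigma N_\sigma}^G\big(\delta_{P_\sigma}\delta_{Q_\sigma}^{-1}\big),\]
where $\ind$ is unnormalized compact induction. These spaces form a complex with $R^0=C_c^\infty(H\backslash G)$. Its differentials are signed sums of Radon transforms; the first one has the components $f\mapsto\int_{(N_\sigma\cap H)\backslash N_\sigma}f(ng)\,dn$.

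\begin{thm}\label{thm:radon}
Let $\mathfrak s$ be a Bernstein component of $G$ such that $C_c^\infty(H\backslash G)_{\mathfrak s}$ is finitely generated, and let $\mathfrak s^\vee$ be the contragredient component. Then
\[\DD_G\big(C_c^\infty(H\backslash G)_{\mathfrak s}\big)\cong R^\bullet_{\mathfrak s^\vee}.\]
\end{thm}

For symmetric pairs, every component is finitely generated \cite{AAG}.

To state some consequences, let $A_\sigma\subset S$ be the subtorus spanned by $\sigma$. It is central in $M_\sigma$. Call $\sigma$ \emph{resonant} for $\pi$ if $\delta_{Q_\sigma}|_{A_\sigma}$ is an exponent of $A_\sigma$ on $\pi_\sigma$. For $\pi\neq0$, let $r(\pi)$ be the largest dimension of a resonant cone. For $\lambda\in\mathfrak a^+$, let $2\rho_G(\lambda)$ be the sum of the positive eigenvalues of $\lambda$ on $\mathrm{Lie}(G)$, and define $\rho_H$ likewise.

\begin{cor}\label{cor}
Let $\pi\neq0$ be any admissible representation of $G$.
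\begin{enumerate}[(i)]
\item $\Ext^i_H(\pi,\CC)=0$ for $i>r(\pi)$. If $r(\pi)=0$, then $m(\pi)$ and $m(\pi^\vee)$ are equal or both infinite.
\item If $\pi$ is tempered, then $r(\pi)$ is at most the largest dimension of a cone of $\Sigma$ on which $\rho_G\leq2\rho_H$.
\item The projective dimension of $\pi|_H$ is the largest $i$ with $H^i(C^\bullet(\pi^\vee))\neq0$. In particular, $\pi|_H$ is projective if and only if $C^\bullet(\pi^\vee)$ is exact in positive degrees.
\end{enumerate}
\end{cor}

The bound in (i) is attained when $H=G$ is semisimple and $\pi$ is the Steinberg representation.

\begin{rem}
When $H=G$ is semisimple and $\Sigma$ consists of the faces of $\mathfrak a^+$, the complex \eqref{eq:C} is that of Aubert \cite{Aubert}. Theorem \ref{thm:dual} is then the duality theorem of Schneider--Stuhler \cite{SS}, in the derived form of Bezrukavnikov \cite{Bez} and Bernstein--Bezrukavnikov--Kazhdan \cite{BBK}. That theorem has been applied to branching laws through the work of Nori--Prasad \cite{NP}; see \cite{Prasad}. There it compares quotients and subrepresentations of one and the same module $\pi|_H$, and $\pi^\vee$ does not appear. For the pair $(\GL_{n+1},\GL_n)$, vanishing and projectivity theorems were proved by Chan--Savin \cite{CS} and Chan \cite{Chan} using derivatives.
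\end{rem}

\begin{rem}
The boundary terms cannot be omitted. For $H=G=\mathrm{PGL}_2(F)$ and $\pi=C^\infty(\mathbb P^1(F))$, we have $m(\pi)=0$ and $m(\pi^\vee)=m^\partial(\pi^\vee)=1$. One may hope that $m(\pi)=m(\pi^\vee)$ for all irreducible $\pi$. We do not prove this. Theorem \ref{thm:main} reduces it to the same question for boundary periods.
\end{rem}

The proof takes place on the building $Y$ of $H$, mapped into the building of $G$. Each point $x\in Y$ gives a congruence subgroup of $G$, and so an idempotent $e_x$ on $\pi$. The spaces $e_x\pi$ form a sheaf on $Y$. We extend it to the visual compactification of $Y$, with Jacquet modules as stalks at infinity. This idea is due to Schneider--Stuhler \cite[Chapter IV]{SS} in the case $H=G$. Their arguments use the action of the congruence subgroups on the building, and in our setting these groups do not act on $Y$. We use instead the spaces $e_ye_x\pi$, which depend on two points. When either point is fixed, they are monotone along the geodesics issuing from it, and their (co)homology in the other variable is computed by contracting these geodesics. Comparing the two computations gives the duality.

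In \S2 we set up the building and the sheaves. The main vanishing theorem is proved in \S3. Theorems \ref{thm:main}, \ref{thm:dual} and \ref{thm:radon} and Corollary \ref{cor} are deduced in \S4. In \S5 we return to $(\GL_n(D),\GL_n(E))$ and its inner forms.

\section{Preliminaries and notation}

\subsection{Buildings and idempotents}
Let $Y$ be the extended Bruhat--Tits building of $H$, with an invariant CAT(0) metric. The action of $H$ is proper and cocompact. By Landvogt \cite[Theorem 2.2.1]{Landvogt}, there is an $H$-equivariant map $\iota$ from $Y$ to the extended building of $G$ with the following property. For each maximal split torus $S'$ of $H$, the apartment of $S'$ is mapped affinely into the apartment of some maximal split torus $T\supset S'$ of $G$.

Cut $Y$ by its own facets, by the inverse images of the facets of $G$, and by the integral level sets of the coordinates on the central factor given by a basis of the $F$-rational characters of $H$. This is a locally finite $H$-invariant decomposition into bounded convex polytopes. We triangulate $Y$ by its barycentric subdivision. The stabilizer $H_c$ of a simplex $c$ is compact and open, and it fixes $c$ pointwise. Fix $H$-invariant orientations, with incidence numbers $[c:c']$.

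The space $Y$ is an increasing union of finite convex subcomplexes. For example, take the fixed point sets of small compact open subgroups of $H$ and bound the central coordinates by integers.

Fix an integer $k\geq0$. For $x\in Y$, let $U_x=U_x^{(k)}\subset G$ be the compact open subgroup of level $k$ attached in \cite[\S I.2]{SS} to the facet containing $\iota(x)$. We use the following standard properties of these groups.
\begin{enumerate}
\item[(U1)] We have $hU_xh^{-1}=U_{hx}$ for $h\in H$. The group $U_x=U_c$ depends only on the open simplex $c$ containing $x$, and $U_{c'}\subset U_c$ if $c'$ is a face of $c$. As $k$ grows, the groups $U_x^{(k)}$ decrease and form a basis of neighborhoods of $1$.
\item[(U2)] Let $x$ vary in the apartment of $S'$, and let $T$ be as above. Then $U_x$ is the product of a subgroup of $Z_G(T)$ which does not depend on $x$ and of its intersections with the root groups of $T$. The intersection with the root group of $\alpha$ is a non-decreasing function of $\alpha(\iota(x))$. It exhausts the root group as $\alpha(\iota(x))\to+\infty$.
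\end{enumerate}
Let $\lambda\in X_*(S')\otimes\mathbb R$, with associated parabolic subgroup $M_\lambda N_\lambda$ of $G$. The product in (U2) gives the Iwahori factorization
\[U_x=U_x^+U_x^0U_x^-\]
into the intersections with $N_\lambda$, $M_\lambda$ and $N_{-\lambda}$. As $x$ moves in the direction $\lambda$, the group $U_x^+$ increases, $U_x^0$ is constant and $U_x^-$ decreases.

Let $V$ be a representation of $G$, not necessarily admissible. Let $e_x,e_x^\pm,e_x^0$ be the averaging operators of these groups. Then
\begin{gather}
e_ce_{c'}=e_{c'}e_c=e_c\quad\mbox{if $c'$ is a face of $c$},\label{eq:face}\\
e_ze_ye_x=e_ze_x\quad\mbox{if $y$ lies on the geodesic $[x,z]$}.\label{eq:geod}
\end{gather}
For \eqref{eq:geod}, take an apartment containing $x$ and $z$ and put $\lambda=z-x$. Then $e_ze_y^+e_y^0=e_z$ and $e_y^-e_x=e_x$. (Compare \cite[Proposition I.3.1]{SS}.) Put
\[V_k=\sum_{x\in Y}e_xV.\]
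These subspaces are $H$-stable, increase with $k$ and exhaust $V$. If $V$ is admissible, then $V_k$ is finitely generated over $H$.

There are two complexes with the same terms,
\[P_i(V)=K^i(V)=\bigoplus_{\dim c=i}e_cV.\]
In the chain complex $P_\bullet(V)$, the differential is made of the inclusions $e_cV\subset e_{c'}V$, multiplied by $[c:c']$. In the cochain complex $K^\bullet(V)$, it is made of the maps $[c:c']e_c:e_{c'}V\to e_cV$. The terms are sums of representations compactly induced from the groups $H_c$, so they are projective. We write $P^k_\bullet$ and $K_k^\bullet$ when the level matters.

We also need the Jacquet lemma, which says that
\begin{equation}\label{eq:jacquet}
e_xV\longrightarrow e_x^0V_{N_\lambda}\quad\mbox{is surjective}.
\end{equation}
It is classical for admissible $V$ \cite[Theorem 3.3.3]{Casselman}. For arbitrary smooth $V$ it is due to Bernstein \cite[\S III.3]{Bernstein}; see also \cite{Bushnell}.

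\subsection{Sheaves on the compactified building}
Let $\bY=Y\sqcup\partial Y$ be the visual compactification \cite[Chapter II.8]{BH}. It is a compact metrizable space on which $H$ acts continuously. Let $o$ be a special point in the apartment of $S$, with stabilizer $H_o$. Let $\mathbb S$ be the set of unit vectors in $\mathfrak a^+$, and let $\xi_\lambda$ be the end of the ray $o+\mathbb R_{\geq0}\lambda$ for $\lambda\in\mathbb S$.

We have $\bY=H_o\cdot\overline{(o+\mathfrak a^+)}$. Each $H$-orbit in $\partial Y$ contains exactly one point $\xi_\lambda$, and this defines a continuous map $\partial Y\to\mathbb S$. If $\lambda$ lies in the interior of $\sigma$, then the stabilizer of $\xi_\lambda$ is $Q_\sigma$, which normalizes $N_\lambda=N_\sigma$. So for $\xi=h\xi_\lambda$ we may put $N_\xi=hN_\lambda h^{-1}\subset G$.

For $y\in\bY$, define a subspace of $V$ by
\[V(y)=\begin{cases}\ker e_y,&y\in Y,\\ \ker(V\to V_{N_y}),&y\in\partial Y.\end{cases}\]

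\begin{lem}\label{lem:open}
For each $v\in V$, the set $\{y\in\bY: v\in V(y)\}$ is open.
\end{lem}
\begin{proof}
At points of $Y$ this follows from \eqref{eq:face}. By equivariance, it remains to consider $v\in V(\xi_\lambda)$ and a sequence $y_n\to\xi_\lambda$. It suffices to show that $v\in V(y_n)$ along a subsequence. Write $y_n=h_na_n$ with $h_n\in H_o$ and $a_n\in\overline{o+\mathfrak a^+}$. We may assume that $h_n\to h$ and $a_n\to a$. Then $ha=\xi_\lambda$, so $a=\xi_\lambda$ and $h$ fixes $\xi_\lambda$.

For large $n$ we have $h_n^{-1}v=h^{-1}v\in V(\xi_\lambda)$. This vector is killed by averaging over some compact open subgroup $N_0\subset N_\lambda$. For large $n$, we have $N_0\subset U_{a_n}$ by (U2) if $a_n\in Y$, and $N_\lambda\subset N_{a_n}$ if $a_n\in\partial Y$. In both cases $h_n^{-1}v\in V(a_n)$.
\end{proof}

A family of subspaces of a vector space will be called \emph{open} if it has the property in Lemma \ref{lem:open}. An open family is the same thing as a subsheaf of the constant sheaf. So for any subspace $W\subset V$, the constant sheaf $W$ on $\bY$ has a quotient $\cF(W)$ with stalks
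\[\cF(W)_y=W/(W\cap V(y)).\]
At $y\in Y$ we identify the stalk with $e_yW$. At $\xi_\lambda$ it is $W_\sigma$.

\subsection{Complexes computing the cohomology}\label{sec:complexes}
We need to view sheaf cohomology on $\bY$ as a complex of smooth representations. Let $A^i$ be the space of functions on $\bY^{i+1}$ which are invariant under $J^{i+1}$ for some compact open subgroup $J\subset H$. Let $\cA^i$ be the sheaf on $\bY$ of their germs along the diagonal. With the Alexander--Spanier differential, $\cA^\bullet$ resolves the constant sheaf $\CC$: on the stalk at $y$, a contraction is given by $f\mapsto f(y,\cdot)$.

A finite open cover of $\bY$ can be shrunk to a cover by compact sets which are stable under some $J$. So $\cA^0$ has partitions of unity. It follows that $\cA^\bullet\otimes\cG$ is a fine resolution of any sheaf $\cG$ of vector spaces, and we use it to define $R\Gamma$ and $R\Gamma_c$. Suppose that $\cG$ is an equivariant quotient of a constant sheaf with smooth fibre. Then a global section of $\cA^i\otimes\cG$ is given on a finite open cover by finitely many smooth vectors. By shrinking the cover as above, we see that it is fixed by an open subgroup.

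A finitely filtered complex whose $p$-th graded piece has cohomology only in degree $p$ is functorially quasi-isomorphic to the $E_1$-complex of its spectral sequence. We apply this twice to an $H$-stable subspace $W\subset V$.

First, suppose that $W\supset V_k$. Then $\cF(W)$ is constant on each open simplex $c$, with stalk $e_cV$. The filtration by skeleta gives
\begin{equation}\label{eq:int}
R\Gamma_c(Y,\cF(W))\cong K^\bullet(V).
\end{equation}
Second, the fan $\Sigma$ triangulates $\mathbb S$. The part of $\partial Y$ lying over the open cell of $\sigma$ is the product of that cell with the profinite set $H/Q_\sigma$. Hence the higher direct images of $\cF(W)|_{\partial Y}$ on $\mathbb S$ vanish. The direct image is constant on the cell of $\sigma$ with stalk $\Ind_{Q_\sigma}^HW_\sigma$, and its generization maps are those of \eqref{eq:C}. So
\begin{equation}\label{eq:bdry}
C^\bullet(W)\cong\mathrm{Cone}\big(W\to R\Gamma(\partial Y,\cF(W))\big)[-1].
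\end{equation}

\section{A vanishing result on the compactified building}
The goal of this section is the following theorem.

\begin{thm}\label{thm:vanish}
Let $V$ be any representation of $G$. Then $H^i(\bY,\cF(V_k))=0$ for $i>0$, and the natural map $V_k\to H^0(\bY,\cF(V_k))$ is bijective.
\end{thm}

We begin with a homotopy lemma.

\begin{lem}\label{lem:homotopy}
Let $Z$ be a locally compact metrizable space and let $Z'\subset Z$ be closed. Let $(L_z)_{z\in Z}$ be an open family of subspaces of a vector space $L$, and let $\cG$ be the sheaf with stalks $L/L_z$. Let $f:Z\times[0,1]\to Z$ be continuous, with
\[f_0=\mathrm{id},\qquad f_1(Z)\subset Z',\qquad f_t(Z')\subset Z',\qquad L_{f_t(z)}\subset L_z\]
for all $t$ and $z$. Then the restriction $H^*(Z,\cG)\to H^*(Z',\cG)$ is bijective.
\end{lem}
\begin{proof}
Let $\mathrm{pr}$ be the projection to $Z$. By the last condition, the identity of $L$ induces a morphism $f^*\cG\to\mathrm{pr}^*\cG$. So we get a map $H^*(Z,\cG)\to H^*(Z\times[0,1],\mathrm{pr}^*\cG)$. Its restriction to $Z\times\{t\}$ is an endomorphism $f_t^*$ of $H^*(Z,\cG)$. This endomorphism does not depend on $t$, because $\mathrm{pr}^*$ is bijective on cohomology by proper base change. Hence $f_1^*$ is the identity. The same holds on $Z'$. Thus the map induced by $f_1:Z\to Z'$ is inverse to the restriction.
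\end{proof}

\subsection{Contracting geodesics}
\begin{lem}\label{lem:first}
Let $x\in Y$. Let $Z$ be $\bY$, or a finite convex subcomplex of $Y$ containing $x$. Then the natural map $e_xV\to R\Gamma(Z,\cF(e_xV))$ is a quasi-isomorphism.
\end{lem}
\begin{proof}
Let $z\in Z$ and let $y\in Y$ lie on the segment or ray from $x$ to $z$. We claim that
\[e_xV\cap V(y)\subset V(z).\]
Let $w\in e_xV$ with $e_yw=0$. If $z\in Y$, then $e_zw=e_ze_yw=0$ by \eqref{eq:geod}. If $z\in\partial Y$, take an apartment containing the ray and use the factorization in its direction. Since $U_y^0U_y^-\subset U_x$, we have
\begin{equation}\label{eq:ray}
e_yw=e_y^+w\qquad\mbox{for all }w\in e_xV.
\end{equation}
As $U_y^+\subset N_z$, the claim follows.

Let $f_t(z)$ be the point at distance $\min(d(x,z),(1-t)/t)$ from $x$ on the way to $z$. By the claim, Lemma \ref{lem:homotopy} applies with $Z'=\{x\}$. The stalk at $x$ is $e_xV$.
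\end{proof}

\begin{lem}\label{lem:second}
Let $Z$ be a convex subcomplex of $Y$ and let $y\in Z$. Then the chain complex $\bigoplus_{c\subset Z}e_ye_cV$ is a resolution of $e_yV$.
\end{lem}
\begin{proof}
Put $E=e_yV$ and $E_x=e_ye_xV\subset E$. By \eqref{eq:face}, the annihilators $E_x^\perp\subset E^*$ form an open family. The linear dual of our complex is the simplicial cochain complex of the sheaf on $Z$ with stalks $E^*/E_x^\perp$. If $x'\in[x,y]$, then $E_x\subset E_{x'}$ by \eqref{eq:geod}. So Lemma \ref{lem:homotopy} applies to the geodesic contraction of $Z$ to $y$. Since $E_y=E$, the cohomology of the dual complex is $E^*$ in degree $0$.
\end{proof}

For $H=G$, the next proposition is the theorem of Schneider--Stuhler \cite[Theorem II.3.1]{SS} and Meyer--Solleveld \cite{MS}.

\begin{prop}\label{prop:res}
Let $Z$ be a convex subcomplex of $Y$. Let $V$ be a vector space with idempotents $e_c$, $c\subset Z$, which satisfy \eqref{eq:face} and \eqref{eq:geod}. Then the chain complex $\bigoplus_{c\subset Z}e_cV$ is a resolution of $\sum_{c\subset Z}e_cV$. In particular, $P_\bullet(V)$ is a projective resolution of $V_k$ for every representation $V$ of $G$.
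\end{prop}
\begin{proof}
By passing to a direct limit, we may assume that $Z$ is finite. On $Z$, the definition of the sheaves $\cF(W)$ and the proofs of Lemmas \ref{lem:first} and \ref{lem:second} use only \eqref{eq:face} and \eqref{eq:geod}. By Lemma \ref{lem:second}, the complex of sheaves $\bigoplus_{c\subset Z}\cF(e_cV)$ on $Z$ is a finite left resolution of $\cF(V)$. Apply $R\Gamma(Z,\cdot)$ and use Lemma \ref{lem:first}. We find that the composite
\[\bigoplus_{c\subset Z}e_cV\longrightarrow V\longrightarrow R\Gamma(Z,\cF(V))\]
is a quasi-isomorphism. The left side lies in cohomological degrees $\leq0$ and the right side in degrees $\geq0$. So the left side has homology only in degree $0$, and this homology injects into $V$.
\end{proof}

We now extend Lemma \ref{lem:second} to points at infinity.

\begin{lem}\label{lem:third}
Let $\xi\in\partial Y$, and let $E_c$ be the image of $e_cV$ in $V_{N_\xi}$. Then the chain complex $\bigoplus_{c\subset Y}E_c$ is a resolution of the image of $V_k$ in $V_{N_\xi}$.
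\end{lem}
\begin{proof}
We may assume that $\xi=\xi_\lambda$, with $\lambda$ in the interior of $\sigma$. Let $Y'\subset Y$ be the union of the apartments of the maximal split tori of $H_\sigma$. It is the extended building of $H_\sigma$, and it is a convex subcomplex of $Y$.

Let $\phi_t(x)$ be the point at distance $t$ from $x$ on the ray to $\xi$. On $Y'$ this is translation by $t\lambda$. Each closed simplex of $Y$ has the form $uc$ with $u\in N_\sigma\cap H$ and $c\subset Y'$, and $u$ fixes $c+t\lambda$ pointwise for large $t$. Hence there is a continuous function $\theta:Y\to\mathbb R_{\geq0}$ such that $\phi_{\theta(x)}(x)\in Y'$ for all $x$.

By \eqref{eq:ray}, we have $E_x\subset E_{\phi_t(x)}$ for $t\geq0$. Pass to linear duals as in Lemma \ref{lem:second}, and apply Lemma \ref{lem:homotopy} to $f_t(x)=\phi_{t\theta(x)}(x)$. It shows that the inclusion
\[\bigoplus_{c\subset Y'}E_c\longrightarrow\bigoplus_{c\subset Y}E_c\]
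is a quasi-isomorphism.

For $x\in Y'$, we have $E_x=e_x^0V_\sigma$ by \eqref{eq:jacquet}. The idempotents $e_x^0$ on $V_\sigma$ satisfy \eqref{eq:face}. They also satisfy \eqref{eq:geod}, by the same proof as before: two points of $Y'$ lie in an apartment of $H_\sigma$, and (U2) gives a product decomposition of $U_x\cap M_\sigma$. Now apply Proposition \ref{prop:res} to $Y'$ and $V_\sigma$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:vanish}}
Consider the complex of sheaves on $\bY$ with terms
\[\cE_i=\bigoplus_{\dim c=i}\cF(e_cV).\]
It is a finite left resolution of $\cF(V_k)$. This is checked on stalks, by Lemma \ref{lem:second} at the points of $Y$ and by Lemma \ref{lem:third} at the points of $\partial Y$. We have a commutative square
\[\begin{array}{ccc}
P_\bullet(V)&\longrightarrow&R\Gamma(\bY,\cE_\bullet)\\
\downarrow&&\downarrow\\
V_k&\longrightarrow&R\Gamma(\bY,\cF(V_k)),
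\end{array}\]
whose right arrow is therefore a quasi-isomorphism. Cohomology on the compact space $\bY$ commutes with direct sums, so the top arrow is a quasi-isomorphism by Lemma \ref{lem:first}. So is the left arrow, by Proposition \ref{prop:res}. Hence the bottom arrow is a quasi-isomorphism. \qed

\section{Proof of the main theorems}

\subsection{Proof of Theorem \ref{thm:dual}}
Let $W$ be an $H$-stable subspace with $V_k\subset W\subset V$. We have
\[R\Gamma_c(Y,\cF(W))\cong\mathrm{Cone}\big(R\Gamma(\bY,\cF(W))\to R\Gamma(\partial Y,\cF(W))\big)[-1].\]
By \eqref{eq:int} and \eqref{eq:bdry}, the map $W\to R\Gamma(\bY,\cF(W))$ thus induces a morphism $C^\bullet(W)\to K_k^\bullet(V)$ in the derived category. It is functorial in $W$. For $W=V$ we denote it by
\[\eta_k:C^\bullet(V)\longrightarrow K_k^\bullet(V).\]
Let $l\geq k$. The sheaf $\cF(V)$ of level $l$ maps onto the sheaf $\cF(V)$ of level $k$, and this map is the identity over $\partial Y$. So $\eta_k$ is the composite of $\eta_l$ with the projection $K_l^\bullet(V)\to K_k^\bullet(V)$. Applying Theorem \ref{thm:vanish} for $W=V_k$, we obtain the following.

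\begin{prop}\label{prop:eta}
For every representation $V$ of $G$, the restriction of $\eta_k$ to $C^\bullet(V_k)$ is an isomorphism. Consequently $C^\bullet(V_k)\to C^\bullet(V)$ has a left inverse, and $K_l^\bullet(V)\to K_k^\bullet(V)$ has a right inverse, in the derived category of representations of $H$.
\end{prop}

Now let $\pi$ be admissible. The spaces $e_c\pi$ and $e_c\pi^\vee$ are finite dimensional and dual to each other. The differentials of $K^\bullet(\pi)$ and $P_\bullet(\pi^\vee)$ are transposes of each other. Sending $(s,s')$ to the function $h\mapsto\langle s,hs'\rangle$, we get
\begin{equation}\label{eq:KP}
K^\bullet(\pi)=\Hom_H(P_\bullet(\pi^\vee),C_c^\infty(H)).
\end{equation}
By Proposition \ref{prop:res}, the right side is $\DD_H((\pi^\vee)_k)$. Theorem \ref{thm:dual} now follows from Proposition \ref{prop:eta}. \qed

\subsection{Proof of Theorem \ref{thm:main}}
Fix a Haar measure on $H$. Put $\mathbb E^i=\HH^i(C^\bullet(\pi))$ and $\mathbb E_k^i=\HH^i(C^\bullet(\pi_k))$, so that $\mathbb E^i=\varinjlim\mathbb E^i_k$. Since homology commutes with direct limits, we also have
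\[\Ext^i_H(\pi^\vee,\CC)=\varprojlim\Ext^i_H((\pi^\vee)_k,\CC).\]
We give this space the inverse limit topology.

\begin{prop}\label{prop:les}
Let $\pi$ be any admissible representation of $G$. There is a long exact sequence
\[\cdots\to B^{i-1}(\pi)\to\mathbb E^i\to H_{-i}(H,\pi)\to B^i(\pi)\to\mathbb E^{i+1}\to\cdots.\]
There is an injection $\mathbb E^i\to\Ext_H^i(\pi^\vee,\CC)$ with dense image, which is bijective if either space is finite dimensional. In particular $\mathbb E^i=0$ for $i<0$.
\end{prop}
\begin{proof}
The long exact sequence comes from $0\to C^{\geq1}(\pi)\to C^\bullet(\pi)\to\pi\to0$. By \eqref{eq:KP}, integration over $H$ identifies the coinvariants of $K^\bullet(\pi)$ with $\Hom_H(P_\bullet(\pi^\vee),\CC)$. So the morphisms $\eta_k$ give compatible maps $\mathbb E^i\to\Ext^i_H((\pi^\vee)_k,\CC)$. By Proposition \ref{prop:eta}, the composite
\[\mathbb E_k^i\to\mathbb E^i\to\Ext^i_H((\pi^\vee)_k,\CC)\]
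is bijective for each $k$. Hence the map from the direct limit to the inverse limit is injective with dense image. If either limit is finite dimensional, then the dimensions of the $\mathbb E_k^i$ are bounded, and both systems stabilize.
\end{proof}

This proves Theorem \ref{thm:main}(i). For (ii), we compute the middle arrow. If $\ell^\vee\in\Hom_H(\pi^\vee,\CC)$, then $\ell^\vee\circ e_c$ is a smooth linear form on $\pi^\vee$. So it is a vector of $e_c\pi$, which we denote by $e_c\ell^\vee$.

\begin{lem}\label{lem:formula}
If $\ell^\vee$ lies in the image of $\mathbb E_k^0$, then its image in $H_0(H,\pi)$ is the class of
\[\sum_{c\bmod H}\frac{(-1)^{\dim c}}{\vol(H_c)}\,e_c\ell^\vee.\]
\end{lem}
\begin{proof}
Under $\eta_k$, the map $C^\bullet(\pi_k)\to\pi_k$ becomes
\[\nu:K^\bullet(\pi)\cong R\Gamma_c(Y,\cE_\bullet)\to R\Gamma(\bY,\cE_\bullet)\cong P_\bullet(\pi)\to\pi_k.\]
The restriction of $\cF(e_c\pi)$ to the closed simplex $\bar c$ is the constant sheaf $e_c\pi$. These restrictions form a quotient complex $\cE'_\bullet$ of $\cE_\bullet$. By Lemma \ref{lem:first}, we have
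\[R\Gamma(\bY,\cE_\bullet)\cong R\Gamma(\bY,\cE'_\bullet)=R\Gamma_c(Y,\cE'_\bullet).\]
So $\nu$ can be computed with simplicial cochains on $Y$. It is represented by
\[K^\bullet(\pi)\xleftarrow{\ \sim\ }D\longrightarrow D'\xleftarrow{\ \sim\ }P_\bullet(\pi)\longrightarrow\pi_k,\]
where
\[D=\bigoplus_{c,b}e_be_c\pi,\qquad D'=\bigoplus_{b\subset\bar c}e_c\pi.\]
The summand indexed by the pair of simplices $(c,b)$ has degree $\dim b-\dim c$. For $z=(z_{cb})$ of degree $j$, we take
\[(dz)_{cb}=\sum_{b'}[b:b']\,e_bz_{cb'}-(-1)^j\sum_{c'}[c':c]\,z_{c'b}.\]
The map $D\to K^\bullet(\pi)$ sums $z_{cb}$ over the vertices $c$. In degree $0$, the map $P_\bullet(\pi)\to D'$ sends the summand of a vertex $c$ identically to the summand $(c,c)$.

For $z\in D'$ of degree $0$, put $\mathrm{tr}(z)=\sum_c(-1)^{\dim c}z_{cc}$. If $z'$ has degree $-1$, then each $z'_{cb}$ occurs twice in $\mathrm{tr}(dz')$, with opposite signs. So $\mathrm{tr}:D'\to\pi_k$ is a chain map. It extends the augmentation of $P_\bullet(\pi)$, so it represents the last two arrows above.

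The terms of $D$ are projective, so its coinvariants $D_H$ compute $\HH^*(D)$. Integration over $H$ identifies $D_H$ with the invariant families $(z_{cb})$ whose support is finite modulo $H$. Consider the family with $z_{cc}=e_c\ell^\vee$ and $z_{cb}=0$ for $b\neq c$. It is a cocycle, since
\[(dz)_{cb}=[b:c](e_be_c\ell^\vee-e_b\ell^\vee)=0.\]
It maps to the $0$-cocycle defined by $\ell^\vee$. It is the integral over $H$ of $\sum_{c\bmod H}\vol(H_c)^{-1}z_{cc}\in D$. Applying $\mathrm{tr}$ to this element gives the formula.
\end{proof}

Suppose now that $m(\pi)$ and $m(\pi^\vee)$ are finite. Then Lemma \ref{lem:formula} applies to every $\ell^\vee$ once $k$ is large. So the pairing in Theorem \ref{thm:main}(ii) is
\begin{equation}\label{eq:pairing}
(\ell,\ell^\vee)=\sum_{c\bmod H}\frac{(-1)^{\dim c}}{\vol(H_c)}\,\langle e_c\ell^\vee,e_c\ell\rangle\qquad(k\gg0).
\end{equation}
The weights here are those of the Euler--Poincar\'e functions of Kottwitz \cite{Kottwitz}.

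By exactness at $H_0(H,\pi)$, a form $\ell$ is orthogonal to all $\ell^\vee$ if and only if it factors through $B^0(\pi)$. Thus one kernel consists of the boundary periods of $\pi$. The right side of \eqref{eq:pairing} is unchanged when $\pi$ and $\pi^\vee$ are interchanged. So Proposition \ref{prop:les} and Lemma \ref{lem:formula}, applied to $\pi^\vee$, show that the other kernel consists of the boundary periods of $\pi^\vee$. Both $m(\pi)-m^\partial(\pi)$ and $m(\pi^\vee)-m^\partial(\pi^\vee)$ are then equal to the rank of the pairing. \qed

\subsection{Proof of Theorem \ref{thm:radon}}
Take $V=C_c^\infty(G)$ with the left regular action. All our constructions commute with the right action of $G$, which is smooth on each complex that occurs. So Proposition \ref{prop:eta} holds in the derived category of $H\times G$.

Integration over $N_\sigma$ identifies $V_\sigma$ with $C_c^\infty(N_\sigma\backslash G)\otimes\delta_{P_\sigma}$. The group $H_\sigma$ acts freely and properly on $N_\sigma\backslash G$. Hence $H_*(H_\sigma,V_\sigma\otimes\delta_{Q_\sigma}^{-1})$ is concentrated in degree $0$, and integration over $H_\sigma$ identifies it with $\ind_{H_\sigma N_\sigma}^G(\delta_{P_\sigma}\delta_{Q_\sigma}^{-1})$. Thus the derived $H$-coinvariants of $C^\bullet(V)$ form the complex $R^\bullet$. By the Iwasawa decomposition of $H_\sigma$, the component of the differential from $\sigma$ to $\tau$ is, up to its incidence sign, integration over $(H_\sigma N_\sigma\cap N_\tau)\backslash N_\tau$ for a suitable invariant measure.

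Put $X_k=P_\bullet^k(V)_H$ and $X_k'=K_k^\bullet(V)_H$. Their terms are finite sums of the projective representations $C_c^\infty(H_cU_c\backslash G)$. As in \eqref{eq:KP}, the form $\int_Gff'$ on $V$ gives
\[X_k'=\Hom_G(X_k,C_c^\infty(G)),\]
and the projections $X_l'\to X_k'$ are dual to the inclusions $X_k\to X_l$. These projections have right inverses in the derived category, so $X_k\to X_l$ is injective on homology.

By Proposition \ref{prop:res}, the homology of $\varinjlim X_k$ is $H_*(H,V)$, which is $C_c^\infty(H\backslash G)$ in degree $0$. So the $X_k$ are resolutions of an increasing and exhaustive sequence of subrepresentations of $C_c^\infty(H\backslash G)$. By the finite generation hypothesis, $(X_k)_{\mathfrak s}$ resolves $C_c^\infty(H\backslash G)_{\mathfrak s}$ for all large $k$. For such $k$ we have
\[(X_k')_{\mathfrak s^\vee}=\DD_G(C_c^\infty(H\backslash G)_{\mathfrak s}),\]
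and the projections $(X_l')_{\mathfrak s^\vee}\to(X_k')_{\mathfrak s^\vee}$ are quasi-isomorphisms for all $l\geq k$.

By Proposition \ref{prop:eta}, the restriction of $\eta_k$ to $C^\bullet(V_l)$ therefore induces an isomorphism on the $\mathfrak s^\vee$-components of the derived $H$-coinvariants. Letting $l\to\infty$, we see that $\eta_k$ induces an isomorphism $R^\bullet_{\mathfrak s^\vee}\cong(X_k')_{\mathfrak s^\vee}$. \qed

\subsection{Proof of Corollary \ref{cor}}
(i) We prove that $H_i(H,\pi)=0$ for $i>r(\pi)$, by induction on $\dim S$ and for all pairs at once. If $S$ is trivial, then $H$ is compact and there is nothing to prove.

Let $\sigma\neq0$ and put $W=\pi_\sigma\boxtimes\delta_{Q_\sigma}^{-1}$. The torus $A_\sigma$, embedded diagonally in $M_\sigma\times H_\sigma$, acts locally finitely on $W$. So $W_j=H_j(A_\sigma,W)$ vanishes unless $\sigma$ is resonant and $j\leq\dim\sigma$. By the Koszul complex, $W_j$ is a subquotient of a finite sum of copies of $W$. It is therefore an admissible representation of $(M_\sigma\times H_\sigma)/A_\sigma$.

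Consider the subgroup $H_\sigma/A_\sigma$ of this group. Its split rank is smaller than $\dim S$. As its fan we may take the images $\bar\tau$ of the cones $\tau\in\Sigma$ containing $\sigma$. The Jacquet module of $W_j$ at $\bar\tau$ is $H_j(A_\sigma,\pi_\tau\otimes\delta_{Q_\sigma}^{-1})$, and the relevant modulus character is $\delta_{Q_\tau}\delta_{Q_\sigma}^{-1}$. So if $\bar\tau$ is resonant for $W_j$, then $\tau$ is resonant for $\pi$. Hence $r(W_j)\leq r(\pi)-\dim\sigma$ whenever $W_j\neq0$.

The induction hypothesis and the Hochschild--Serre spectral sequence now give $H_b(H_\sigma,W)=0$ for $b>r(\pi)$. By \eqref{eq:ss}, we get $B^{-i}(\pi)=0$ for $i>r(\pi)$. By Proposition \ref{prop:les}, $H_i(H,\pi)$ injects into $B^{-i}(\pi)$ for $i\geq1$. This proves the vanishing.

If $r(\pi)=0$, then all the $W_j$ vanish and $B^\bullet(\pi)=0$. So $\mathbb E^0\cong H_0(H,\pi)$, and the last assertion of (i) follows from Proposition \ref{prop:les}.

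(ii) Let $\varpi$ be a uniformizer of $F$, with $|\varpi|=q^{-1}$, and let $\lambda\in\sigma\cap X_*(S)$. By Casselman's criterion, the eigenvalues of $\lambda(\varpi)$ on $\pi_\sigma$ have absolute value at most $\delta_{P_\sigma}^{1/2}(\lambda(\varpi))=q^{-\rho_G(\lambda)}$. If $\sigma$ is resonant, then one of them is $q^{-2\rho_H(\lambda)}$. So $\rho_G\leq2\rho_H$ on $\sigma$.

(iii) Apply Proposition \ref{prop:eta} to $\pi^\vee$ and dualize by means of \eqref{eq:KP}. We find that each inclusion $\pi_k\subset\pi_{k+1}$ splits over $H$. So $\pi|_H$ is the direct sum of $\pi_0$ and the quotients $\pi_{k+1}/\pi_k$, and its projective dimension is the maximum of those of the $\pi_k$.

Each $\pi_k$ has a finite resolution by finitely generated projective representations. Hence its projective dimension is the top degree in which $\DD_H(\pi_k)\cong C^\bullet((\pi^\vee)_k)$ has cohomology. By Proposition \ref{prop:eta}, the cohomology of $C^\bullet(\pi^\vee)$ is the increasing union of the cohomologies of these complexes. \qed

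\section{The pair $(\GL_n(D),\GL_n(E))$ and its inner forms}
Let $E/F$ be a quadratic field extension. Let $\mathsf A$ be any central simple $F$-algebra of degree $2n$ containing $E$. Let $\mathsf B=M_s(\mathsf C)$ be the centralizer of $E$, where $\mathsf C$ is a division algebra. The case $\mathsf A=M_n(D)$, $\mathsf B=M_n(E)$ is the one studied in \cite{Lu}.

View a character $\mu$ of $E^\times$ as a character of $\mathsf B^\times$ through the reduced norm. Let $\pi$ be an irreducible representation of $\mathsf A^\times$ with central character $\mu^n|_{F^\times}$. We apply our results to the representation $\pi\boxtimes\mu^{-1}$ of $(\mathsf A^\times\times\mathsf B^\times)/F^\times$ and to the diagonal subgroup $H=\mathsf B^\times/F^\times$.

Write $\mathsf A=M_s(\mathsf A_0)$, where $\mathsf A_0$ is the centralizer of $M_s(F)$. Then $\dim_F\mathsf A_0=2\dim_F\mathsf C$. So the nonzero weights of $S$ in $\mathsf A$ are the roots of $H$, with doubled multiplicities. We may take for $\Sigma$ the set of faces of the Weyl chamber. A cone of dimension $j$ corresponds to a composition $s=s_0+\cdots+s_j$, and to the Levi pair
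\[\prod_i\GL_{s_i}(\mathsf C)\subset\prod_i\GL_{s_i}(\mathsf A_0).\]
On the smaller group, the modulus character for $\mathsf A^\times$ is the square of that for $\mathsf B^\times$. Hence the coefficients in \eqref{eq:ss} are $J_\sigma(\pi)\otimes\mu^{-1}$, where $J_\sigma$ is the \emph{normalized} Jacquet functor. The boundary terms are thus products of branching problems of the same kind, with the same character $\mu$.

\begin{thm}
Let $\{\kappa_1,\dots,\kappa_t\}$ be the cuspidal support of $\pi$. Let $d_a$ be the degree over $F$ of the algebra on which $\kappa_a$ is defined, and let $\omega_a$ be its central character. Call a nonempty set $I\subset\{1,\dots,t\}$ balanced if $\sum_{a\in I}d_a=2n_I$ is even and $\prod_{a\in I}\omega_a=\mu^{n_I}|_{F^\times}$. Let $N$ be the largest number of parts in a partition of $\{1,\dots,t\}$ into balanced sets.
\begin{enumerate}[(i)]
\item $\Ext^i_H(\pi\otimes\mu^{-1},\CC)=0$ for $i\geq N$.
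\item If $N=1$, then \eqref{eq:pairing} is a perfect pairing between $\Hom_{\mathsf B^\times}(\pi,\mu)$ and $\Hom_{\mathsf B^\times}(\pi^\vee,\mu^{-1})$.
\item If $N=2$, then the two kernels of this pairing are spanned by the closed orbit integrals \eqref{eq:closed}.
\end{enumerate}
\end{thm}
\begin{proof}
The two Hom spaces are finite dimensional because $(\mathsf A^\times,\mathsf B^\times)$ is a symmetric pair \cite{Delorme}. This is all that was used in the proof of Theorem \ref{thm:main}(ii).

Each irreducible subquotient of $J_\sigma(\pi)$ distributes the cuspidal support of $\pi$ among the blocks of the Levi subgroup. So a resonant cone of dimension $j$ gives a partition into $j+1$ balanced sets. Thus $r(\pi\boxtimes\mu^{-1})\leq N-1$, and the same bound holds for the contragredient. Part (i) follows from Corollary \ref{cor}.

Non-resonant cones contribute nothing to \eqref{eq:ss}. If $N=1$, then $B^0=0$ and there are no nonzero boundary periods. If $N=2$, then
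\[B^0=\bigoplus_{\dim\sigma=1}H_0(H_\sigma,J_\sigma(\pi)\otimes\mu^{-1}),\]
so the boundary periods are sums of integrals \eqref{eq:closed}. The same holds for the contragredient. Now (ii) and (iii) follow from Theorem \ref{thm:main}(ii).
\end{proof}

\end{document}
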